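# The classification of Yang–Mills instantons on the Euclidean Schwarzschild manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all finite-energy unitary instantons on the Euclidean Schwarzschild manifold, in every rank, with no assumption on symmetry, decay or holonomy. They correspond to polystable parabolic bundles on $\mathbb P^1\times\mathbb P^1$ and are parametrised by matrix data of ADHM type. Each moduli space of irreducible $SU(n)$ instantons of fixed type is smooth and connected, and we compute its dimension. For $SU(2)$ we determine exactly which types occur. We also list all $SU(2)$ instantons of unit energy, answering a question of Nagy and Oliveira.

## 1. Introduction

The Euclidean Schwarzschild manifold is $X=\mathbb R^2\times S^2$ with the complete Ricci-flat metric given, up to scale, by
$$g=4V\,d\theta^2+V^{-1}dr^2+r^2g_{S^2},\qquad V=1-1/r,\quad r\ge1,\quad \theta\in\mathbb R/2\pi\mathbb Z .$$
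An *instanton* is a smooth anti-self-dual unitary connection $A$ with finite energy $\mathcal E(A)=\frac1{8\pi^2}\int|F_A|^2$. The choice of orientation is immaterial, since $X$ has an orientation-reversing isometry.

### Previous results

Instantons on $\mathbb R^4$ were classified in 1978 [ADHM]. The same problem on $X$, which is not hyperkähler, goes back to Charap and Duff [CD]. They found one irreducible $SU(2)$ instanton, of energy 1, and a sequence of energies $2q^2$, which Etesi and Hausel [EH] showed to be abelian. Further static, spherically symmetric solutions appear in [BR, MT]. Etesi and Jardim [EJ] computed the dimensions of the possibly empty moduli spaces of certain rapidly decaying instantons.

To my knowledge, the strongest result so far is that of Nagy and Oliveira [NO], who classified the *spherically symmetric* $SU(2)$ instantons. The irreducible ones have energy in $(0,2)$, and those of energy 1 form a 2-sphere. They single out the description of the full moduli spaces as a forty-year-old problem, and they ask whether the unit-energy moduli space has other components.

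### New results

Put
$$\rho=r-1,\qquad t=\tfrac12(r+\log\rho),\qquad z=e^{-t-i\theta},$$
and let $w$ be a complex coordinate on $S^2$. Then $(z,w)$ identifies $X$ with $Q\setminus D$, where $Q=\mathbb P^1\times\mathbb P^1$ and $D=\{z=0\}$. Write $C_w=\mathbb P^1\times\{w\}$ and $S_z=\{z\}\times\mathbb P^1$. Our conventions are $\mathcal O(D)=\mathcal O(1,0)$ and $\deg\mathcal O(p,q)=p+q$.

A *parabolic bundle* $E$ is a family $(E_a)_{a\in\mathbb R}$ of locally free extensions to $Q$ of one holomorphic bundle on $X$, of the following local form. Near each point of $D$ there are a frame $v_1,\dots,v_n$ of $E_0$ and *weights* $a_j\in[0,1)$ with
$$E_a=\bigoplus_j z^{\lceil a-a_j\rceil}\mathcal O\,v_j. \tag{1}$$
Equivalently, $E$ is a bundle $E_0$ with a weighted flag of subbundles in $E_0|_D$. Morphisms are maps preserving every $E_a$. The graded pieces on $D\cong\mathbb P^1$ split as
$$E_a/E_{a+\varepsilon}\cong\bigoplus_{a_j=a}\mathcal O(d_j)\qquad(0\le a<1),$$
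and we call the integers $d_j$ the *charges*.

A saturated subsheaf $W\subset E_0$ inherits weights at a general point of $D$. Let $\operatorname{pdeg}W$ be $\deg W$ plus the sum of these weights. We call $E$ *stable* if $\operatorname{pdeg}E_0=0$ and $\operatorname{pdeg}W<0$ whenever $0<\operatorname{rk}W<n$. A direct sum of stable bundles is *polystable*.

An instanton $A$ defines a holomorphic bundle on $X$ (see §2). Let $E(A)_a$ be the sheaf of its holomorphic sections that have norm $O(|z|^{a-\varepsilon})$ for every $\varepsilon>0$.

**Theorem 1.** *The map $A\mapsto E(A)$ is a bijection from gauge classes of $U(n)$ instantons on $X$ to isomorphism classes of polystable parabolic bundles of rank $n$. Parallel bundle maps correspond to morphisms, and irreducible instantons to stable bundles. In a suitable gauge near infinity,*
$$A=\bigoplus_j\Big(\nabla^{(d_j)}-i\big(a_j+\tfrac{d_j}{r}\big)d\theta\Big)+o(r^{-1}),\qquad r^4|F_A|_g^2\to\tfrac12\sum_j d_j^2,$$
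*where $\nabla^{(d)}$ is the round connection of degree $d$ on $S^2$. The energy is $\mathcal E(A)=-\mathrm{ch}_2(E_0)-\sum a_jd_j$.*

Thus the holonomy at infinity has eigenvalues $e^{2\pi ia_j}$, and the $d_j$ are the magnetic charges.

The $SU(n)$ instantons are those with $\sum d_j=0$. For them $c_1(E_0)=-sD$, where $s=\sum a_j\in\mathbb Z$. Let $\alpha_1<\dots<\alpha_m$ be the distinct weights and $n_i$ their multiplicities. Put $k_i=c_2(E_{\alpha_i})$, $k_{m+1}=k_1$ and $\alpha_0=\alpha_m-1$. Then
$$k_{i+1}-k_i=\sum_{a_j=\alpha_i}d_j,\qquad \mathcal E(A)=\sum_i(\alpha_i-\alpha_{i-1})k_i .$$
So the *type* $\tau=(\alpha_i,n_i,k_i)$ records exactly the holonomy, the total charge of each of its eigenspaces, and the energy. For $n\ge2$, let $\mathcal M(\tau)$ be the space of irreducible $SU(n)$ instantons of type $\tau$ modulo gauge, with the topology of smooth convergence on compact sets.

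**Theorem 2.** *The space $\mathcal M(\tau)$ is homeomorphic to the moduli space $M(\tau)$ of stable parabolic bundles of type $\tau$. If nonempty, this is a smooth connected quasi-projective variety of complex dimension*
$$\sum_i n_i(k_i+k_{i+1})+1-\tfrac12\Big(n^2+\sum_i n_i^2\Big).$$
*For any holonomy in $SU(n)$ and any prescribed differences $k_{i+1}-k_i$, it is nonempty for all large $k_1$.*

**Theorem 3 (ADHM description).** *Let $k=k_1$. The points of $\mathcal M(\tau)$ correspond bijectively to the orbits of $GL_k\times GL_{k+s}\times GL_k\times GL_{k+s-n}$ on the following data.*

1. *Matrices $P(w),P'(w),B(z),B'(z)$ with entries of degree at most one, satisfying $B'(z)P(w)=P'(w)B(z)$. In the resulting complex*
$$\mathcal O(-1,-1)^k\xrightarrow{(P,B)}\mathcal O(-1,0)^{k+s}\oplus\mathcal O(0,-1)^k\xrightarrow{(B',-P')}\mathcal O^{k+s-n},\tag{2}$$
*the first map must be injective and the second surjective at every point of $Q$.*
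2. *A decreasing flag of subbundles in the restriction to $D$ of the cohomology of (2), with quotients of ranks $n_i$ and degrees $k_{i+1}-k_i$. With the weights $\alpha_i$, it must satisfy the open condition of stability.*

**Theorem 4.** *The nonempty moduli spaces of irreducible $SU(2)$ instantons with holonomy eigenvalues $e^{\pm2\pi i\alpha}$, $0\le\alpha\le\frac12$, are exactly the following connected manifolds.*

| holonomy | integer labels | energy | real dimension |
|---|---|---|---|
| $\alpha=0$ | $k\ge2$ | $k$ | $8k-6$ |
| $0<\alpha<\frac12$ | $l\ge1,\ k\ge0$ | $2\alpha l+(1-2\alpha)k$ | $4(k+l-1)$ |
| $\alpha=\frac12$ | $l\ge1$ | $l$ | $8l-6$ |

*In the middle row the charges are $\pm(k-l)$. The space with $k=0$ is $\mathrm{Rat}_l/PGL_2(\mathbb C)$, the space of rational maps of degree $l$ modulo Möbius transformations of the target.*

In particular, every positive real number is the energy of an irreducible $SU(2)$ instanton.

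**Corollary 5.** *The $SU(2)$ instantons of energy 1 are exactly:*

- *for $\alpha=\frac12$, a 2-sphere of instantons, all spherically symmetric;*
- *for each $0<\alpha<\frac12$, a family $\mathbb C\times\mathbb P^1$ with zero charges;*
- *for each $l\ge2$, the family $\mathrm{Rat}_l/PGL_2(\mathbb C)$ with $\alpha=\frac1{2l}$.*

This answers the question of [NO]. When the holonomy is trivial in the adjoint representation, their sphere is the entire unit-energy moduli space. When other holonomies are allowed, there are unit-energy families of arbitrarily large dimension.

As in Donaldson's complex form of the ADHM classification [D], the data determine the connection through an existence and uniqueness theorem, not a closed formula. For $n\ge3$ we do not determine the exact threshold for nonemptiness.

### Method

We start from the fact, used in [NO], that $g$ is conformal to a Kähler metric with a cusp. Biquard [B] constructed Hermitian–Einstein metrics over such metrics, under hypotheses on the graded pieces that here exclude magnetic charge.

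In §3 we show that finite energy forces quadratic curvature decay. In §4 we treat arbitrary charges and prove Theorem 1, using two general theorems of Mochizuki. Sections 5–7 study the moduli spaces.

## 2. Preliminaries

The metric
$$\hat g=r^{-2}g=4Vr^{-2}(dt^2+d\theta^2)+g_{S^2}$$
is a product Kähler metric on $\Sigma\times S^2$, where $\Sigma\cong\mathbb C$ has coordinate $1/z$. Its Kähler form is $\omega=\omega_\Sigma+\omega_{S^2}$, with $\omega_\Sigma=2r^{-2}dr\wedge d\theta$. Both factors have area $4\pi$. Near $z=0$ the metric on $\Sigma$ is uniformly equivalent to the Poincaré metric.

By conformal invariance, instantons are the Chern connections with $\Lambda F=0$ and $F\in L^2$. From now on, except in §3, norms and the Laplacian $\Delta=\operatorname{div}\operatorname{grad}$ refer to $\hat g$. On radial functions $\Delta=r^2\partial_rV\partial_r$, so
$$\Delta t=0,\qquad\Delta r=1,\qquad\Delta\log\rho=-1,\qquad \Delta r^{-1}\ge r^{-1}\ \text{ for }r\ge3.\tag{3}$$
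A holomorphic section $\sigma$ of a Hermitian bundle satisfies
$$\Delta|\sigma|^2=2|\nabla\sigma|^2-2\langle i\Lambda F\sigma,\sigma\rangle,\qquad \Delta\log|\sigma|\ge-|\Lambda F|.\tag{4}$$

**Lemma 2.1.** *Let $R>1$. If $\Delta f\ge-c$ and $f\le bt+o(r)$ on $\{r\ge R\}$, then $f-bt-c\log\rho$ is bounded there by its maximum on $\{r=R\}$. In particular, a subharmonic function $f\le o(r)$ on $X$ is constant.*

*Proof.* By (3), $f-bt-c\log\rho-\varepsilon t$ is subharmonic and tends to $-\infty$. Apply the maximum principle and let $\varepsilon\to0$. ∎

A Hermitian metric on $E|_X$ is *adapted* if, for frames as in (1), the Gram matrix of the vectors $|z|^{-a_j}v_j$ and its inverse are $O(r^N)$ for some $N$. Riemann's extension theorem, applied to matrix entries, gives two facts about adapted metrics:

- The sections of $E_a$ are the holomorphic sections of norm $O(|z|^ar^N)$ for some $N$, or equivalently of norm $O(|z|^{a-\varepsilon})$ for all $\varepsilon>0$.
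- The morphisms of parabolic bundles are the holomorphic maps over $X$ of norm $O(r^N)$ for some $N$.

We use the following two results.

**Prolongation theorem** ([M1, Theorems 21.3.1–2], in the form [FFO, Theorems 1.1, 1.3, 1.4]). *Suppose a Hermitian holomorphic bundle on $Q\setminus D$ has curvature bounded with respect to the Poincaré metric near $D$. Then the sheaves of sections of norm $O(|z|^{a-\varepsilon})$ for all $\varepsilon>0$ form a parabolic bundle, and the metric is adapted.*

For a Hermitian holomorphic bundle $(E,h)$ on $X$ and a saturated subsheaf $W$ with orthogonal projection $\Pi$, put
$$\deg_hW=\frac i{8\pi^2}\int_X\operatorname{tr}F_W\wedge\omega=\frac1{8\pi^2}\int_X\big(\operatorname{tr}(\Pi\, i\Lambda F_h)-|\bar\partial\Pi|^2\big).\tag{5}$$

**Existence theorem** ([M2, Theorem 2.5, Proposition 2.9], extending [S]). *Suppose $(E,h_0)$ has bounded curvature, $|\Lambda F_{h_0}|\le C/r$ and $\operatorname{tr}\Lambda F_{h_0}=0$. Suppose that $\deg_{h_0}W<0$ for all saturated $W$ of intermediate rank. Then there is a metric $h$, uniformly equivalent to $h_0$, with $\det h=\det h_0$, $\Lambda F_h=0$, $F_h\in L^2$ and $\int\operatorname{tr}F_h^2=\int\operatorname{tr}F_{h_0}^2$.*

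This is Mochizuki's theorem for the integrable weight $1/r$. It requires three properties of the base, which we now check.

1. Bounded subharmonic functions must be harmonic. This follows from Lemma 2.1.
2. A bounded $f\ge0$ with $\Delta f\ge-c/r$ must satisfy $\sup f\le C(c)(1+\int f/r)$. By (3), $f+c/r$ is subharmonic for $r\ge3$. Hence $\sup f\le\sup_{r\le4}f+c$, and the local mean value inequality gives the bound.
3. For the last two conclusions, it suffices to have an exhaustion function whose gradient and complex Hessian are bounded, since the volume is finite. The function $\log r$ is one.

## 3. Finite energy implies quadratic decay

**Proposition 3.1.** *Every instanton on $X$ satisfies $|F|_g=O(r^{-2})$. Equivalently, $|F|_{\hat g}$ is bounded.*

Cherkis and Stern [CS] proved the analogous statement on $\mathbb R^3\times S^1$ and on multi-Taub–NUT spaces. Like them, we use spectral truncations of $\nabla_\theta$.

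*Proof.* On the end, use the conformal product metric
$$g/4V=d\theta^2+\gamma,\qquad\gamma=dt^2+\tfrac{r^2}{4V}g_{S^2}.$$
Its curvature is $O(t^{-2})$. Regard $t$ as $|y|$ for $y\in\mathbb R^3$, and extend $\gamma$ to a metric on $\mathbb R^3$ uniformly equivalent to the Euclidean one.

Bounded $\gamma$-harmonic functions are constant, and the Green kernel is positive and at most $C/|y-y'|$. So if $f$ is bounded, integrable and tends to zero, its potential $\mathcal Gf$ tends to zero. Minkowski's inequality also gives
$$\int_{|y|\le R}(\mathcal Gf)^2\le CR.\tag{6}$$

By $\varepsilon$-regularity, $|F|\to0$. Let $\oint$ denote the average over $\theta$, and put $e(y)=\oint|F|^2$. This function is integrable and tends to zero. The Bochner formula gives
$$\Delta|F|^2\ge2|\nabla F|^2-C(t^{-2}+|F|)|F|^2.\tag{7}$$

*Step 1: the holonomy converges.* Let $\Phi(y)=i\nabla_\theta$, acting on $L^2$ sections over the circle at $y$. It has an orthonormal basis of eigensections of constant length. Its eigenvalues $\lambda_j$ form $n$ cosets of $\mathbb Z$, determined by the holonomy.

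The covariant derivative of $\Phi$ in $y$ is multiplication by $\phi=iF(\cdot,\partial_\theta)$. The Yang–Mills equation says that $\phi$ is divergence-free, and anti-self-duality gives $|F|^2=2|\phi|^2$. Let $\phi_{jk}$ be the matrix entries of $\phi$ in the eigenbasis. For $\psi\in C_c^\infty(\mathbb R)$, second-order perturbation theory gives
$$d\operatorname{tr}\psi(\Phi)=\sum_j\psi'(\lambda_j)\phi_{jj},\qquad \Delta\operatorname{tr}\psi(\Phi)=\sum_{j,k}\frac{\psi'(\lambda_j)-\psi'(\lambda_k)}{\lambda_j-\lambda_k}|\phi_{jk}|^2.\tag{8}$$
The quotient means $\psi''(\lambda_j)$ when $\lambda_j=\lambda_k$.

Since $\sum_k|\phi_{jk}|^2\le e$ for each $j$, we get $|\Delta\operatorname{tr}\psi(\Phi)|\le Ce$. After a cut-off, the bounded function $\operatorname{tr}\psi(\Phi)$ is therefore a constant plus a potential, so it has a limit at infinity.

Take $\psi=e^{2\pi ip\lambda}\chi(\lambda)$, where $p\in\mathbb Z$ and the integer translates of $\chi$ sum to 1. This shows that the traces of all powers of the holonomy converge. Hence the spectrum of $\Phi(y)$ converges to a discrete $\mathbb Z$-periodic set $Z$.

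*Step 2: energy on annuli.* For large $|y|$, let $\bar\lambda_j\in Z$ be the point nearest to $\lambda_j$. Put
$$u=\sum_{\bar\lambda_j\in[0,1)}(\lambda_j-\bar\lambda_j)^2,\qquad e_0=\sum_{\bar\lambda_j=\bar\lambda_k\in[0,1)}|\phi_{jk}|^2 .$$
Then $u\to0$, and $u=\operatorname{tr}\psi(\Phi)$ for a fixed $\psi$. By (8),
$$|du|^2\le4ue_0,\qquad\Delta u\ge2e_0-C\sqrt u\,e.\tag{9}$$
These imply $\Delta\sqrt{u+\varepsilon}\ge-Ce$ for all $\varepsilon>0$. The maximum principle gives $\sqrt u\le C\mathcal Gf$, where $f\ge0$ is nonzero and equals $e$ outside a compact set. So the integral of $u$ over $|y|\le R$ is $O(R)$, by (6).

The $n$ eigensections with $\bar\lambda_j\in[0,1)$ form a pointwise orthonormal frame. The entries of $i\nabla_\theta\phi=[\Phi,\phi]$ are $(\lambda_j-\lambda_k)\phi_{jk}$, and $|\lambda_j-\lambda_k|$ is bounded below when $\bar\lambda_j\ne\bar\lambda_k$. Hence, for some constant $K$,
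$$e\le2e_0+K\oint|\nabla F|^2 .$$
Together with (9) and the average of (7), this gives, for large $|y|$,
$$\Delta(u+Ke)\ge e-o(1)e\ge e/2.$$
Integrate against a radial cut-off whose Laplacian is $O(R^{-2})$. We obtain
$$\int_{R\le|y|\le3R}e\le CR^{-2}\int_{R/2\le|y|\le4R}(u+Ke)\le C/R.\tag{10}$$

*Step 3: the pointwise bound.* Lift to the cover $\theta\in\mathbb R$, and use Euclidean distances in $(\theta,y)$. Take $x$ with $|y(x)|=2R$ large and $F(x)\neq0$. Let $x'$ maximise $(R-|x'-x|)^2|F(x')|$ on the ball $B_R(x)$. Put
$$\sigma=\tfrac12(R-|x'-x|),\qquad \ell=|F(x')|^{-1/2}\ge1 .$$
Then $R^2|F(x)|\le4\sigma^2/\ell^2$, so we may assume $\ell<\sigma$.

In that case $|F|\le4\ell^{-2}$ on $B_\ell(x')$. This ball covers each point of $X$ at most $C\ell$ times. By (7), the mean value inequality and (10),
$$\ell^{-4}=|F(x')|^2\le C\ell^{-4}\int_{B_\ell(x')}|F|^2\le C\ell^{-3}/R .$$
So $\ell\ge R/C\ge\sigma/C$, and $R^2|F(x)|$ is bounded. ∎

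## 4. Proof of Theorem 1

### 4.1 Degrees

The next lemma is modelled on Simpson's treatment of curves [S].

**Lemma 4.1.** *Let $h$ be an adapted metric with bounded curvature, and let $W\subset E|_X$ be a saturated subsheaf. If $W$ extends to a saturated subsheaf of $E_0$, then $\deg_hW=\operatorname{pdeg}W$. Otherwise $\deg_hW=-\infty$.*

*Proof.* Outside a discrete set, $W$ is a subbundle and $i\operatorname{tr}F_W\le C\omega$. So Fubini's theorem applies:
$$\deg_hW=q+\frac1{4\pi}\int_{S^2}\delta(w),\qquad\delta(w)=\frac i{2\pi}\int_{\Sigma\times w}\operatorname{tr}F_W,$$
where $q$ is the degree of $W$ on a general $S_z$.

Fix $w$ such that $\Sigma\times w$ avoids the discrete set. Let $\sigma$ be a nowhere vanishing holomorphic section of $\det W$ on $\Sigma\times w\cong\mathbb C$. Then $f=\log|\sigma|+Cr$ is subharmonic, and its Riesz mass is finite exactly when $\delta(w)>-\infty$.

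In that case $f$ is a harmonic function plus a logarithmic potential bounded above by $O(t)$. After multiplication by the exponential of an entire function, $\sigma$ is therefore meromorphic at $z=0$. So $W|_{\Sigma\times w}$ extends over $C_w$.

Conversely, suppose that $W|_{\Sigma\times w}$ extends, and let $p$ be its degree plus the sum of its weights. For a meromorphic $\sigma$ we have $\log|\sigma|=-pt+O(\log r)$. The circle mean of $f$ is convex in $t$, so the $t$-derivative of the circle mean of $\log|\sigma|$ tends to $-p$. Stokes' theorem gives $\delta(w)=p$. This proves the first assertion.

Now suppose $\deg_hW>-\infty$. Then $W|_{\Sigma\times w}$ extends for almost every $w$. Take a ratio of two Plücker coordinates of $W$ in a rational frame of $E_0$. It is meromorphic on $\Sigma\times\mathbb P^1$, so it is a rational function of $w$ over the field of meromorphic functions on $\Sigma$. At infinitely many $w$ its value lies in the subfield $\mathbb C(z)$. By rational interpolation, it lies in $\mathbb C(z,w)$. Thus $W$ is algebraic and extends. ∎

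### 4.2 From instantons to bundles

Let $A$ be an instanton. By Proposition 3.1 and the prolongation theorem, $E(A)$ is a parabolic bundle with an adapted metric. Lemma 4.1 and (5) give
$$\operatorname{pdeg}W=-\frac1{8\pi^2}\int|\bar\partial\Pi|^2\le0,$$
with equality exactly when $\Pi$ is parallel. So $E(A)$ is stable if $A$ is irreducible. In general $A$ is a sum of irreducible instantons, and $E(A)$ is the corresponding sum of stable bundles.

Let $f:E(A)\to E(A')$ be a morphism. By (4) applied to the section $(1,f)$, the function $\log(1+|f|^2)$ is subharmonic. It is $O(\log r)$, so it is constant by Lemma 2.1. Then (4) gives $\nabla f=0$. Conversely, parallel maps are bounded and holomorphic, so they are morphisms. A parallel isomorphism can be made unitary by polar decomposition. Hence $E(A)$ determines $A$ up to gauge.

### 4.3 From bundles to instantons

Let $E$ be stable. Split the flag on $D$ smoothly, split its graded pieces holomorphically, and extend the splitting smoothly. This identifies $E_0$ with $\bigoplus\mathcal O(0,d_j)$ near $D$ as a smooth bundle. Let $\kappa$ be the round metric on $\mathcal O(0,1)$. Choose a metric $h_0$ on $E|_X$ which near $D$ equals
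$$\bigoplus_j e^{f_j}\kappa^{d_j},\qquad f_j=-2a_jt-d_j\log\rho.\tag{11}$$
This metric is adapted.

For the split holomorphic structure, the Chern connection of (11) is the model connection in Theorem 1. Its $j$-th summand has curvature
$$iF=\tfrac{d_j}2(\omega_{S^2}-\omega_\Sigma),$$
which is anti-self-dual.

The true $\bar\partial$-operator differs from the split one by a smooth $(0,1)$-form $\beta$. The entry of $\beta$ from summand $j$ to summand $i$ pulls back to zero on $D$ unless $a_i>a_j$. Measuring it in $h_0$ multiplies it by $|z|^{a_i-a_j}r^{O(1)}$, and $a_i-a_j>-1$. Hence $\beta$ and all its covariant derivatives are $O(|z|^\varepsilon)$ for some $\varepsilon>0$. So $F_{h_0}$ is bounded with all derivatives, and $\Lambda F_{h_0}=O(|z|^\varepsilon)$.

Next we normalise the determinant. Write $\det E_0=\mathcal O(p,q)$, so that $q=\sum d_j$ and $p+\sum a_j=-q$. Under $\det E|_X\cong\mathcal O(0,q)|_X$ we have
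$$\det h_0=e^{\eta}e^{qr}\kappa^q,$$
where $\eta$ is smooth on $Q$ and constant on $D$. The metric $e^{qr}\kappa^q$ has $\Lambda F=0$, by (3). Replace $h_0$ by $e^{-\eta/n}h_0$. This keeps the previous estimates and makes $\operatorname{tr}\Lambda F_{h_0}=0$.

By Lemma 4.1, the existence theorem applies. It gives an adapted metric $h$ whose Chern connection $A$ is an instanton, so $E(A)=E$. Taking direct sums completes the bijection.

The determinant of $A$ is flat exactly when $q=0$. Since $X$ is simply connected, this is the condition for $A$ to be an $SU(n)$ connection. A parallel unitary isomorphism has constant determinant, so $SU(n)$ and $U(n)$ gauge equivalence agree.

### 4.4 Energy

It suffices to prove the remaining assertions for the instantons just constructed. The existence theorem gives $\mathcal E(A)=-\int_X\mathrm{ch}_2(h_0)$.

Errors of size $O(|z|^\varepsilon)$ contribute no Chern–Simons boundary term, so we may use the model connection near $D$. Cutting off the functions $f_j$ near $D$ gives a smooth connection on $E_0$. By Stokes' theorem, this cut-off lowers $\int\mathrm{ch}_2$ by
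$$\sum_j d_j\lim_{t\to\infty}\big(-\tfrac12\partial_tf_j\big)=\sum_j a_jd_j .$$
The energy formula follows.

### 4.5 Asymptotics

The identity $\iota:(E,h_0)\to(E,h)$ is holomorphic and bounded, with bounded inverse. Let $\mu(t)$ and $m(t)$ be the means of $|\iota|^2+C/r$ and $|\nabla\iota|^2$ over the level sets of $t$. By (3) and (4), $\mu''\ge ct^{-2}m$ for large $C$ and $t$, with $c>0$. A bounded convex function satisfies $\int^\infty t\mu''\,dt<\infty$. Therefore
$$\int^\infty m(t)\,\frac{dt}t<\infty .$$

The universal cover of the end has bounded geometry. A unit ball in it at level $t_0$ lies in a region $t_0/C\le t\le Ct_0$, $|\theta-\theta_0|\le Ct_0$. The integral of $|\nabla\iota|^2$ over this ball is at most $C\int_{t_0/C}^{Ct_0}m\,dt/t$, which tends to zero.

Both connections have curvature bounded with all derivatives. For $A$ this follows from Proposition 3.1 and Yang–Mills regularity. Elliptic estimates therefore bound all derivatives of $\iota$, and interpolation gives $|\nabla^j\iota|\to0$ for $j\ge1$.

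In the gauge given by the unitary part of $\iota$, the difference between $A$ and the model thus tends to zero in $C^1(\hat g)$. Converting to $g$-norms gives the stated asymptotics. ∎

## 5. The algebraic moduli spaces

In this section $E$ is stable, of rank $n\ge2$ and type $\tau$.

The space $M(\tau)$ exists and is quasi-projective, and stability is a Zariski open condition [MY]. Real weights cause no difficulty. Stability depends on the weights only through the signs of finitely many affine functions with integer coefficients, so the weights can be replaced by rational ones.

### 5.1 Monads

**Lemma 5.1.** *Let $G$ be a bundle with $E_0(-D)\subset G\subset E_0$. Then $H^0(G(p,q))=0$ for $p+q\le0$, and $H^2(G(p,q))=0$ for $p+q\ge-2$.*

*Proof.* If $p+q\le0$, a nonzero section of $E_0(p,q)$ would give a rank-one subsheaf with $\operatorname{pdeg}\ge0$.

The group $H^2(G(p,q))$ is a quotient of $H^2(E_0(p-1,q))$, which is dual to $\operatorname{Hom}(E_0,\mathcal O(-1-p,-2-q))$. If $p+q\ge-2$, the kernel of a nonzero such map has degree at least $\deg E_0+1$. It carries all the weights but one, so its parabolic degree is positive. This contradicts stability. ∎

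If $c_1(G)=-s'D$, Riemann–Roch gives
$$\chi(G(p,q))=(n(p+1)-s')(q+1)-c_2(G).$$
In particular,
$$c_2(G)=h^1(G(0,-1))\ge0,\qquad c_2(G)+s'-n=h^1(G)\ge0.\tag{12}$$

*Proof of Theorem 3.* Apply Beilinson's spectral sequence for the Koszul resolution of the diagonal of $Q$ (cf. [Bu]). Its terms are $H^*(G(p,q))\otimes\mathcal O(p,q)$ with $p,q\in\{-1,0\}$. By Lemma 5.1 only $H^1$ occurs. So $G$ is the cohomology of a monad (2), with $(k,s)$ replaced by $(c_2(G),s')$.

There are no higher Ext groups among the four line bundles, and no nonzero maps from a later term of (2) to an earlier one. Hence isomorphisms of cohomology bundles lift uniquely to isomorphisms of monads. These form the stated group. Conversely, the cohomology of (2) has rank $n$, $c_1=-sD$ and $c_2=k$. Take $G=E_0$ and apply Theorem 1. ∎

### 5.2 Smoothness and dimension

Let $\mathcal A$ be the sheaf of endomorphisms of $E_0$ that preserve the flag, or a given refinement of it. Deformations of the bundle with this flag have tangent space $H^1(\mathcal A)$ and obstructions in $H^2(\mathcal A)$ [Y].

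The trace pairing gives $\mathcal A^\vee\subset\mathcal A(D)$. By Serre duality, $H^2(\mathcal A(p,q))^*$ therefore embeds in $H^0(\mathcal A(-1-p,-2-q))$. The endomorphisms of $E$ are scalars, so a nonzero one vanishes nowhere. Hence
$$H^2(\mathcal A)=H^2(\mathcal A(-1,0))=H^2(\mathcal A(0,-1))=0.\tag{13}$$

So $M(\tau)$ is smooth of dimension $1-\chi(\mathcal A)$, computed for the unrefined flag. Let $\mathrm{Gr}_i$ be the graded piece of weight $\alpha_i$. It has degree $\delta_i=k_{i+1}-k_i$. The quotient $\mathcal End(E_0)/\mathcal A$ is filtered by the bundles $\mathcal Hom_D(\mathrm{Gr}_i,\mathrm{Gr}_j)$ with $i>j$. Thus
$$\begin{aligned}\chi(\mathcal A)&=n^2-2nk_1-\sum_{i>j}(n_in_j+n_i\delta_j-n_j\delta_i)\\&=\tfrac12\Big(n^2+\sum_i n_i^2\Big)-\sum_i n_i(k_i+k_{i+1}).\end{aligned}$$
This gives the dimension in Theorem 2.

### 5.3 Connectedness

Consider increasing chains $(\mathcal F_j)_{j\in\mathbb Z}$ of torsion-free sheaves of rank $n$ on $Q$, with $\mathcal F_{j+n}=\mathcal F_j(D)$, $c_1(\mathcal F_j)=jD$ and prescribed $c_2(\mathcal F_j)\ge0$. Require that along $S_\infty\cup C_\infty$ the chain be locally free and identified with the chain of a fixed complete flag in the trivial bundle. Such chains have a fine moduli space, the *affine Laumon space*. It is smooth, connected and quasi-projective ([FGK]; see [FR, §2.1]).

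We reduce to this fact by restricting to lines, in the spirit of [W]. Let $E,E'\in M(\tau)$. A bundle of rank at least two on $\mathbb P^1$ has $\mathcal O(-N)$ as a subbundle for all large $N$. By induction, two bundles on $\mathbb P^1$ of the same rank and degree have complete flags with the same degrees. So $E$ and $E'$ refine to complete chains $\mathcal F_\bullet$ and $\mathcal F'_\bullet$ with the same Chern classes. Index them so that $c_1(\mathcal F_0)=c_1(\mathcal F_0')=0$. Their second Chern classes are nonnegative by (12).

Let $L$ be $S_\infty$ or $C_\infty$. By (13), the deformations of $\mathcal F_\bullet$ are unobstructed and $H^1(\mathcal A)\to H^1(\mathcal A|_L)$ is onto. The map $\mathcal A|_L\to\mathcal End(\mathcal F_0|_L)$ is generically an isomorphism, so it is also onto on $H^1$.

The Kuranishi family of $\mathcal F_\bullet$ therefore induces a complete deformation of $\mathcal F_0|_L$. This bundle has degree zero, so its general deformation is trivial. Hence a general small deformation of $\mathcal F_\bullet$ can be framed along $S_\infty\cup C_\infty$. The same holds for $\mathcal F'_\bullet$.

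In the Laumon space, the locally free chains whose coarsening to type $\tau$ is stable form a Zariski open set, which is therefore connected. Its image in $M(\tau)$ meets the components of both $E$ and $E'$. So $M(\tau)$ is connected.

### 5.4 Nonemptiness for large $k_1$

We use an explicit algebraic version of Taubes' idea of adding small instantons. Fix the weights $a_j$, and choose integers $d_j$ with $\sum_{a_j=\alpha_i}d_j=k_{i+1}-k_i$.

Call a bundle $G$ on $Q$ *good* if $c_1(G)=0$, $G|_D\cong\bigoplus\mathcal O(d_j)$, and $G$ is trivial on a general $C_w$. The bundle $\bigoplus\mathcal O(0,d_j)$ is good. Put
$$N=n+\sum|d_j|,\qquad b(G)=\sum_{0<l<n}h^0\big((\wedge^lG)(N,N)\big).$$

**Claim.** *For each good $G$ there is a good $G'$ with $c_2(G')=c_2(G)+1$ and $b(G')\le\max(b(G)-1,0)$.*

Choose a general point $x=(z_0,w_0)$, and a frame $e_1,\dots,e_n$ of $G$ near $C=C_{w_0}$. If $b(G)>0$, we can number the frame so that some section $\sigma$ counted by $b(G)$ has a coefficient $\sigma_{1J}(x)\ne0$ with $J\subset\{3,\dots,n\}$.

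Let $G^+\supset G$ allow the coefficient of $e_2$ a simple pole along $C$. For $\varepsilon\ne0$, let $G_\varepsilon\subset G^+$ consist of the sections $\sum s_je_j$ with
$$(z-z_0)\operatorname{Res}_Cs_2=\varepsilon z\,s_1|_C .$$
This is the kernel of a surjection $G^+\to\mathcal O_C(1)$. So it is locally free, with $c_1=0$ and $c_2=c_2(G)+1$. It agrees with $G$ on $D$ and away from $C$, so it is good.

A section of $(\wedge^lG_\varepsilon)(N,N)$ can have poles only in the coefficients $\sigma_{2J}$ with $J\subset\{3,\dots,n\}$, and
$$(z-z_0)\operatorname{Res}_C\sigma_{2J}=\varepsilon z\,\sigma_{1J}|_C .$$
In particular $\sigma_{1J}(x)=0$. These sections lie in the fixed finite-dimensional space $H^0((\wedge^lG^+)(N,N))$. Any limit of them as $\varepsilon\to0$ has no poles and still satisfies $\sigma_{1J}(x)=0$. So $G'=G_\varepsilon$ proves the claim for small $\varepsilon$.

Thus for every large $c_2$ there is a good $G$ with $b(G)=0$. Let $W\subset G$ be saturated of rank $0<l<n$, with $\det W=\mathcal O(p,q)$. Restricting to $C_w$ and to $D$ gives $p\le0$ and $q\le\sum|d_j|$. If $p+q\ge-n$, then $p,q\ge-N$, which contradicts $b(G)=0$. So $\deg W<-n$.

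Put $\lambda_j=a_j-1$ for the $s$ largest weights, and $\lambda_j=a_j$ for the others. Define
$$E_a=\bigoplus_j z^{\lceil a-\lambda_j\rceil}\mathcal O\,v_j,$$
using local frames $v_j$ of $G$ that respect the splitting on $D$. This does not depend on the frames, because $|\lambda_i-\lambda_j|\le1$.

The parabolic bundle $E$ has the required weights and differences $k_{i+1}-k_i$. It has $c_1(E_0)=-sD$, and $k_1-c_2(G)$ is independent of $G$. Since $E_0\subset G$, its subsheaves of intermediate rank have degree less than $-n$. So $E$ is stable.

## 6. The bijection is a homeomorphism

Let $A^\nu,A\in\mathcal M(\tau)$ correspond to $E^\nu,E\in M(\tau)$.

**Suppose $E^\nu\to E$.** We adapt the argument for compact surfaces [DK]. Represent the $E^\nu$ by smoothly converging $\bar\partial$-operators on one smooth bundle with a fixed flag. Let $h_1$ be a metric of the form (11) with the terms $d_j\log\rho$ omitted. It is adapted for every $E^\nu$. The estimate of $\beta$ in §4.3 shows that its curvatures are uniformly bounded, the entries between equal weights now being merely bounded.

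Let $\iota_\nu$ be the identity map from $(E^\nu,h_1)$ to $E^\nu$ with its instanton metric. Scale the latter so that $\max_{r\le2}|\iota_\nu|=1$. By (4) and Lemma 2.1, $|\iota_\nu|\le r^C$ with $C$ independent of $\nu$. The mean value inequality gives $\int_{r\le3}|\iota_\nu|^2\ge c>0$.

By Uhlenbeck's theorems, any subsequence of $A^\nu$ has a further subsequence that converges, modulo gauge and away from finitely many points, to an instanton $A^\infty$. The maps $\iota_\nu$ subconverge to a nonzero holomorphic map, which extends over those points by Hartogs' theorem. It is $O(r^C)$, so it is a morphism $E\to E(A^\infty)$.

By Theorem 1 this map is parallel. Since $A$ is irreducible, $A^\infty\cong A$. No energy is lost, so no bubbling occurs, and $A^\nu\to A$.

**Suppose $A^\nu\to A$.** Choose $N$ large, so that each $G_i=E_{\alpha_i}(N,N)$ is globally generated and has no higher cohomology. Define $G_i^\nu$ in the same way. Lemma 5.1 gives
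$$h^0(G_i^\nu)\ge\chi(G_i^\nu)=h^0(G_i).$$

Sections $\sigma$ of $G_i^\nu$ are the holomorphic sections of $E^\nu(0,N)|_X$ with $\log|\sigma|\le(N-\alpha_i)t+O(\log r)$. By (4), Lemma 2.1 and the mean value inequality,
$$|\sigma|\le C|z|^{\alpha_i-N}r^C\|\sigma\|_{L^2(r\le3)}\quad\text{for }r\ge2,$$
uniformly in $\nu$. So families that are orthonormal in $L^2(r\le3)$ subconverge to orthonormal families in $H^0(G_i)$.

The dimensions are therefore eventually equal. Along a further subsequence of any subsequence, we obtain bases of $H^0(G_1^\nu)$, compatible with the subspaces $H^0(G_i^\nu)$, that converge on compact sets to such a basis of $H^0(G_1)$.

The parallel volume forms identify $\det G_1^\nu$ with the fixed bundle $\mathcal O(nN-s,nN)$. So the $n\times n$ minors of these bases lie in a fixed finite-dimensional space, and they converge uniformly on $Q$. Hence $G_1^\nu$ is eventually globally generated, and its map from $Q$ to the Grassmannian converges to that of $G_1$.

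On $D$, the sections of $G_i$ span the $i$-th subbundle of the flag. By semicontinuity of rank, the same eventually holds for $G_i^\nu$, so the flags converge too. Thus $E^\nu\to E$.

Together with §5, this proves Theorem 2. ∎

## 7. The case of $SU(2)$

*Proof of Theorem 4.* Theorems 1 and 2 give the energies, the dimensions and connectedness. It remains to decide which spaces are nonempty.

We use one observation. Suppose a rank-two bundle has no sections, is trivial on a general $S_z$, and has no summand of positive degree on a general $C_w$. Then a subsheaf $\mathcal O(p,q)$ has $p,q\le0$ and $(p,q)\ne(0,0)$. So its degree is negative.

*The case $\alpha=0$.* Here $s=0$, and (12) forces $k=k_1\ge2$. Given $k\ge2$, choose distinct $w_1,\dots,w_k$. Let $E_0$ be the kernel of
$$\mathcal O(0,1)\oplus\mathcal O(0,k-1)\to\bigoplus_{i=1}^k\mathcal O_{C_{w_i}}(1),$$
where the map is $(1,z)$ for $i=1$ and $(z,1)$ otherwise. Then $c_1=0$ and $c_2=k$. The bundle is trivial on a general $C_w$. It is trivial on $S_0$, hence on a general $S_z$. A section is a pair of forms in $w$ of degrees $1$ and $k-1$ that vanish at $k$ points, so it is zero. By the observation, $E_0$ is stable.

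*The case $0<\alpha\le\frac12$.* The weights are $\alpha$ and $1-\alpha$, and $s=1$. Put $l=k_1$, and put $k=k_2$ if $\alpha<\frac12$. Then (12) forces $l\ge1$ and $k\ge0$. Both weights lie in $(0,1)$. So, whatever the flag, $E$ is stable exactly when every rank-one subsheaf of $E_0$ has negative degree.

For $0\le j\le l$, two coprime forms of degrees $l+j$ and $l-j$ give an exact sequence on $\mathbb P^1$,
$$0\to\mathcal O(-l)\to\mathcal O(j)\oplus\mathcal O(-j)\to\mathcal O(l)\to0 .$$
Let $\xi_j$ be its class. The class $\xi_j+z\xi_0\in H^1(Q,\mathcal O(1,-2l))$ defines an extension
$$0\to\mathcal O(0,-l)\to E_0\to\mathcal O(-1,l)\to0 .$$
This bundle has $c_1=-D$ and $c_2=l$, and it has no sections. It is trivial on $S_\infty$ and equals $\mathcal O\oplus\mathcal O(-1)$ on each $C_w$. So the observation applies, which settles $\alpha=\frac12$.

For $\alpha<\frac12$ we also need a line subbundle of degree $l-k$ in $E_0|_D=\mathcal O(j)\oplus\mathcal O(-j)$. One exists for $j=\max(l-k,0)$.

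Finally, let $k=0$. The monad of §5.1 for $G=E_{1-\alpha}$ reduces to $\mathcal O(-1,0)^2$, so $E_{-\alpha}=\mathcal O^2$. The parabolic structure is then a subbundle $\mathcal O(-l)\subset\mathcal O_D^2$, that is, a rational map of degree $l$, taken modulo $\operatorname{Aut}\mathcal O^2$. Every such map gives a stable bundle, because the resulting $E_0\subset\mathcal O^2$ has no sections. ∎

*Proof of Corollary 5.* A parabolic line bundle of degree zero is $\mathcal O(-q,q)$ with weight 0. So reducible $SU(2)$ instantons have energy $2q^2\ne1$. By Theorem 4, energy 1 occurs in exactly three cases:

- $\alpha=\frac12$ and $l=1$;
- $0<\alpha<\frac12$ and $(l,k)=(1,1)$;
- $k=0$ and $\alpha=\frac1{2l}$, with $l\ge2$.

The third case is described in Theorem 4. In the first two, (2) presents $E_0$ as the cokernel of
$$(P,B):\mathcal O(-1,-1)\to\mathcal O(-1,0)^2\oplus\mathcal O(0,-1).$$
Pointwise injectivity forces $P=(1,w)$ after a change of basis. Stability forces $B\ne0$, since otherwise $\mathcal O(-1,1)$ is a summand. So $E_0$ is classified by the zero $z_0\in\mathbb P^1$ of $B$. Every $z_0$ occurs, because Möbius transformations of $z$ preserve the degrees of subsheaves.

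Each of these bundles is invariant under rotations of $S^2$. For $\alpha=\frac12$ there is no flag, so we get a 2-sphere of instantons. They are spherically symmetric by the injectivity in Theorem 1, so they are those of [NO].

For $(l,k)=(1,1)$ we must also choose a line subbundle of degree zero in $E_0|_D$. If $z_0=0$, then $E_0|_D=\mathcal O(1)\oplus\mathcal O(-1)$, which has none. If $z_0\ne0$, then $E_0|_D=\mathcal O^2$, and the choices form a $\mathbb P^1$. The moduli space is therefore $\mathbb C\times\mathbb P^1$. ∎
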